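\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Db}{\bar{D}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Optical design of multi-reflector systems for extended sources,
mass transfer with bounded capacity and Fermat's principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which transformations of a light field can be carried out, up to
an arbitrarily small error, by finitely many mirrors inside a given domain.
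They are the feasible points of a mass transfer problem whose constraints are
conservation of \'etendue, reciprocity and an inequality of Fermat type. If the
size of the system is not restricted, every symplectic map of a convex bundle
of rays is a $C^\infty$ limit of ray tracing maps.
\end{abstract}

\section{Introduction}

Let $D\subset\R^{n+1}$, $n\ge1$, be a bounded domain, the housing of an optical
instrument, and place finitely many mirrors in it. A ray enters $D$, is
reflected a number of times, and leaves at another point in another direction.
The entering rays depend on $2n$ parameters and carry a natural measure $\mu$,
the \emph{\'etendue}. The action of the instrument is recorded by the joint
distribution $\pi$ of entering and leaving rays, which we call its
\emph{plan}. The designer is given $D$ and $\pi$ and has to find the mirrors.

For a single plane wave front, Glimm and Oliker \cite{GO} showed that two
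mirrors produce any output intensity with the right total energy. The mirrors
solve the dual of a Monge-Kantorovich problem, and the dual constraint is a form
of Fermat's principle. A real source, however, is extended: it emits a set of
rays of positive \'etendue. Controlling such sets is the basic problem of
nonimaging optics \cite{WMB}.

Two restrictions are classical. The ray tracing map is symplectic, so it
preserves $\mu$, and light paths are reversible. Plakhov, Tabachnikov and
Treschev \cite{PTT} asked which symplectic maps come from mirrors, and the
question is repeated in the problem lists \cite{OP,OP2}. A mirror is a function
of $n$ variables and a symplectic map is a function of $2n$ variables, so one
expects to solve a general design problem only approximately. Two results in this
direction are known. Glutsyuk \cite{Gl} approximated Hamiltonian maps by
compositions of reflections and of \emph{inverses} of reflections, and asked
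what can be done without the inverses. Plakhov \cite[Chapter 4]{Pl} determined
all scattering laws of rough surfaces. This is the case in which each ray leaves
at the point where it came in.

In this paper we solve the approximate design problem in every dimension and
for every piecewise smooth housing. Let $a(y,v)=a(y,-v)>0$ be a fictitious
refractive index, depending on the position $y\in\Db$ and the direction
$v\in S^n$. Let $l_a$ be the least optical length, for this index, of a path in
$\Db$ from the point of entry to the point of exit. We prove that \emph{a
reversible plan with marginals at most $\mu$ can be approximated by mirror
systems in $D$ if and only if}
\begin{equation}\label{intro}
\int l_a\,d\pi\le\int_D\int_{S^n}a(y,v)\,dv\,dy\qquad\text{\emph{for every }}a.
\end{equation}
The inequality involves only the points of entry and exit. Thus moving light
takes room, while rearranging its directions takes none. The attainable plans
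form a convex set, and the best value of any linear figure of merit is the value
of a linear program. As applications we find when a housing admits an
asymptotically lossless transfer of one bundle of rays onto another. We also
show that, in a large enough fixed housing, a body can be hidden with
arbitrarily small error from any symmetric set of directions that is not of
full measure.

If the size of the system is free, a stronger approximation holds. \emph{Every
symplectic embedding of a compact convex set of rays crossing a hyperplane is a
$C^\infty$ limit of ray tracing maps}, and the systems are physical: every ray
meets the mirrors once each, in the same order, with no obstruction. This
answers the question of \cite{PTT} up to closure for such sets of rays.
Glutsyuk's specific question \cite{OP} allows only mirrors close to a given
closed convex one. We show that its answer is negative.

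All of this is within geometrical optics. We give no bound for the number of
mirrors, and we do not characterize the maps that are realized exactly.

The necessity of (\ref{intro}) is Santal\'o's formula. The difficulty in the
converse is that the light may fill the whole phase space of $D$, so that a
mirror meant for one ray stands in the way of many others. We construct thin
plates which turn each ray as prescribed and lose almost no light, even when all
directions are in use. Several ideas are borrowed. They are Turaev's
approximation of symplectic maps by H\'enon maps \cite{Tu}, Katok's
approximation of measure preserving maps \cite{Ka}, Plakhov's packing of
cavities at many scales \cite{Pl}, and the routing through a random intermediate
state of Valiant and Brebner \cite{VB}. Our measures on paths are relatives of
the generalized flows of Brenier \cite{Br} and of the congested transport of
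\cite{CJS}. Condition (\ref{intro}) is a continuous form of the metric
criterion for multicommodity flows \cite{OK}.

Section \ref{stpr} contains the definitions and the necessary conditions.
Systems of unrestricted size are treated in section \ref{seq}. In section
\ref{weak} we introduce weak solutions, in which rays may turn freely on a
family of hyperplanes, and replace them by mirrors. In section \ref{var} weak
solutions are obtained from (\ref{intro}). Section \ref{MK} describes the
resulting mass transfer problem and its dual. The main theorem and its
consequences are in section \ref{main}.

\section{Statement of the problem}\label{stpr}

Points of $\R^{n+1}$ are written $y=(x,z)$, and the $z$-axis is called vertical.
We denote by $B$ the open unit ball of $\R^n$ and by $b_n$ its volume. The
\'etendue of the rays $(y,v)$ crossing a hypersurface with unit normal $\nu$ and
area element $d\sigma$ is
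\[
d\mu=|\langle v,\nu\rangle|\,dv\,d\sigma(y).
\]
On a horizontal hyperplane $d\mu=dx\,d\xi$, where $\xi\in B$ is the horizontal
part of $v$. Put $d\Lambda=dy\,dv$ on $\R^{n+1}\times S^n$. We use the
classical facts \cite{Ta} that free flight and reflection preserve $\mu$ and
the symplectic form $d\xi\wedge dx$, and that $d\Lambda=d\mu\,dt$, where $t$ is
the length along trajectories.

\emph{Throughout, $D$ is a bounded connected Lipschitz domain whose boundary is
smooth outside a closed set of zero area.} The points of
$\Sigma=\partial D\times S^n$ are called \emph{ports}. We regard $\mu$ as a
measure on $\Sigma$ carried by the ports that point into $D$. A ray leaving $D$
at $y$ in the direction $v$ is recorded by the port $(y,-v)$. A \emph{plan} is a
finite nonnegative measure on $\Sigma\times\Sigma$, and $\pi^*$ is the image of
$\pi$ under the exchange of the two factors.

A \emph{reflector system} $R$ is a finite family of disjoint compact smooth
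hypersurfaces with boundary in $D$. Suppose that the ray entering at a port $s$
makes finitely many transversal reflections at interior points of the mirrors,
and then reaches $\partial D$ transversally at a smooth point. Its exit port is
denoted by $P_R(s)$. The ray tracing map $P_R$ is a measure preserving
involution of its domain. We put $\pi_R=(\id,P_R)_\#\mu$.

\begin{definition}
A plan $\pi$ is \emph{realizable} in $D$ if there are reflector systems $R_k$ in
$D$ and plans $\pi_k\le\pi_{R_k}$ that converge weakly to $\pi$.
\end{definition}

The inequality allows one to ignore rays that carry no light. Realizable plans
form a weakly closed set. A plan dominated by a realizable one is realizable, as
one sees by approximating its density by continuous functions.

\begin{remark}\label{measure}
Let $P$ be a measure preserving injection defined on $G\subset\Sigma$. The plan
$(\id,P)_\#(\mu|_G)$ is realizable exactly when $P_{R_k}\to P$ in measure on
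$G$ for some systems $R_k$. Indeed, the first marginals of $\pi_k$ have
densities between $0$ and $1$ that converge weakly to $1_G$. They therefore
converge in $L^1$, and Lusin's theorem gives the assertion.

For measure preserving injections, $P_k\to P$ in measure if and only if
$\mu(P_k(A)\triangle P(A))\to0$ for each measurable $A$ in the domain of $P$.
Hence this convergence passes to inverses and to finite compositions. Here $P_k$
may be undefined on a set whose measure tends to zero.
\end{remark}

\begin{problem}\label{pmain}
Given $D$, find all plans that are realizable in $D$.
\end{problem}

An \emph{index} is a positive continuous function $a$ on $\Db\times S^n$ that is
even in $v$. Let
\[
l_a(y,y')=\inf_\gamma\int a(\gamma,\dot\gamma)\,dt,
\]
where $\gamma$ runs over rectifiable curves in $\Db$ from $y$ to $y'$,
parametrized by length. Since $D$ is Lipschitz, $l_a$ is a distance comparable
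to the Euclidean one. We also regard it as a function of two ports.

\begin{definition}
Let $\hat\pi$ be the smallest measure that dominates both $\pi$ and $\pi^*$. The
plan $\pi$ is \emph{admissible} if
\begin{gather}
\text{the marginals of $\hat\pi$ are at most $\mu$},\label{E}\\
\int l_a\,d\hat\pi\le\int_{D\times S^n}a\,d\Lambda\quad\text{for every index }a.
\label{F}
\end{gather}
\end{definition}

\begin{lemma}\label{nec}
Every realizable plan is admissible.
\end{lemma}
\begin{proof}
The plan $\pi_R$ is symmetric and satisfies (\ref{E}). The number
$l_a(s,P_R(s))$ is at most the integral of $a$ along the trajectory of $s$.
Different trajectories are disjoint in $D\times S^n$ and $d\Lambda=d\mu\,dt$, so
$\pi_R$ satisfies (\ref{F}). If $\pi_k\le\pi_{R_k}$ and $\pi_k\to\pi$, then any
weak limit point of $\pi_{R_k}$ has the same three properties and dominates
$\pi$. Hence it dominates $\hat\pi$.
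\end{proof}

\begin{remark}\label{norms}
It is enough to test (\ref{F}) on Finsler metrics, that is, on indices that are
restrictions of norms in $v$. Let $\bar a(y,\cdot)$ be the largest norm below
$a(y,\cdot)$. Then $\bar a$ is an index and $l_{\bar a}=l_a$. To see the latter,
push a curve slightly into $D$, replace it by a fine polygon, and replace each
side by a zigzag that attains the convex envelope.
\end{remark}

\section{Ray tracing maps of sequential systems}\label{seq}

The rays crossing a horizontal hyperplane upwards form the set
$\mathcal R=\R^n\times B$. Let $K\subset\mathcal R$ be a compact set of rays
issued from $z=0$. A \emph{sequential system on $K$} consists of finitely many
disjoint compact mirrors in a slab $0<z<d$ with the following property. Each ray
of $K$ meets each mirror once, in a fixed order, transversally and at an
interior point, and stays in the open slab until it arrives at $z=d$. The
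arriving ray defines the ray tracing map $P:K\to\mathcal R$.

For polynomials $V$ on $\R^n$ consider the maps of $\R^{2n}$
\[
\Delta(X,Y)=(X+Y,Y),\qquad M_V(X,Y)=(X,Y+\nabla V(X)).
\]
The next lemma is a version of Turaev's theorem \cite{Tu}.

\begin{lemma}\label{words}
Every compactly supported Hamiltonian diffeomorphism of $\R^{2n}$ is a limit, in
$C^\infty$ on compact sets, of maps
\begin{equation}\label{word}
M_{V_m}\Delta M_{V_{m-1}}\cdots\Delta M_{V_0},\qquad m\text{ odd}.
\end{equation}
\end{lemma}
\begin{proof}
For $V=-\frac32|X|^2$ we have $(\Delta M_V)^3=\id$. So the parity of $m$ is no
restriction, and the maps (\ref{word}) form a group. For $V=-\frac12|X|^2$ the
map $M_V\Delta M_V$ is $(X,Y)\mapsto(Y,-X)$. Thus the group contains the flows of
the Hamiltonians $V(X)$ and $V(Y)$. By conjugation it contains those of
$V(Y+SX)$, with $S$ a symmetric matrix.

In particular, it contains the flows of the powers of every linear form
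$\langle\alpha,Y\rangle+\langle\beta,X\rangle$ with $\alpha\ne0$. These powers
span all polynomials. It remains to approximate the given Hamiltonian, with its
derivatives, by a polynomial in $(t,X,Y)$ on a large ball, and to apply the
Lie-Trotter product formula.
\end{proof}

\begin{theorem}\label{smooth}
Let $K\subset\mathcal R$ be compact and convex, and let $\Phi$ be a symplectic
embedding of a neighborhood of $K$ into $\mathcal R$. There are sequential
systems on $K$ whose ray tracing maps converge to $\Phi$ on $K$ with all
derivatives.
\end{theorem}
\begin{proof}
Let $\lambda$ be large, $m$ odd, and $e$ a horizontal unit vector. The axis of
the system is a polygonal line from the origin to $(0,d)$, $d=m\lambda^2$. It
has $m+1$ horizontal sides of length $\lambda^{3/2}$, with directions
$e,-e,\dots,e,-e$. They alternate with $m$ upward vertical sides of length
$\lambda^2$.

Fix an orthonormal frame of $e^\perp$ and carry it along the axis by the
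reflections that take each side's direction to the next. The frame on the last
side does not depend on $m$. Given a point of a side, we assign coordinates
$(X,Y)$ to a ray if it meets the normal hyperplane through that point at
$\lambda X$ and the transversal part of its direction is $Y/\lambda$. These
coordinates are symplectic. The limits below are taken as $\lambda\to\infty$,
in $C^\infty$ on compact sets.

\emph{Entrance and exit.} The first mirror is a compact piece of the paraboloid
$|y|-\langle y,e\rangle=\lambda$. It reflects the ray $(0,\xi)$ into the ray with
$X=\Pi(\xi)$ and $Y=0$, where $\Pi$ is the stereographic projection from $e$ of
the upper hemisphere. After scaling by $1/\lambda$, the ray $(x,\xi)$ becomes
$(x/\lambda,\xi)$ and the paraboloid becomes fixed. By Taylor's formula the
reflection converges to a map
\[
A(x,\xi)=(\Pi(\xi),N(\xi)x),
\]
where $N(\xi)$ is a matrix. The limit is symplectic, so $N(\xi)$ is invertible
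and $A$ is a symplectic embedding of $\mathcal R$ into $\R^{2n}$.

The last mirror lies on the image of this paraboloid under $z\mapsto d-z$. By
reversing the rays we see that its action converges to the inverse of a
symplectic embedding $A':\mathcal R\to\R^{2n}$, independent of $m$.

\emph{Sides.} Passage along a horizontal side converges to the identity. Passage
along a vertical side adds $Y/\sqrt{1-|Y|^2/\lambda^2}$ to $X$, and converges to
$\Delta$.

\emph{Corners.} Let the axis turn at $c$ from the direction $u$ to $u'$, and put
$\nu=(u'-u)/\sqrt2$. We use a compact piece of the mirror
\[
\Bigl\{c+y-\tfrac1{\sqrt2}V(y^\perp/\lambda)\,\nu\ :\ y\perp\nu\Bigr\},
\]
where $y^\perp$ is the projection of $y$ to $u^\perp$. For $V=0$ the coordinates
$(X,Y)$ do not change. In general, after scaling by $1/\lambda$, this is a smooth
perturbation of size $1/\lambda$ of the flat mirror. To first order the
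reflection law adds $\nabla V(X)/\lambda$ to the transversal part of the
direction. Hence the reflection converges to $M_V$.

It follows that for any map $\Psi$ of the form (\ref{word}) with
$\Psi A(K)\subset A'(\mathcal R)$, the corner mirrors can be chosen so that the
composition of all reflections converges on $K$ to $(A')^{-1}\Psi A$.

\emph{Absence of obstruction.} For fixed $\Psi$ the rays of $K$ stay within
$O(\lambda)$ of the axis, and each mirror is needed only within $O(\lambda)$ of
its vertex. A side is at distance at least $\lambda^{3/2}$ from every vertex
other than its ends. A corner mirror has slope $O(1/\lambda)$ and is met at an
angle close to $\pi/4$, so it is met only once. The rays start inside the first
paraboloid. After reflection they are almost parallel to its axis and do not
meet the chosen piece again. The last paraboloid is treated by reversal.

Since $\Pi$ takes values in $z>0$, the rays run along the first side at height
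at least $c_0\lambda$, for some $c_0>0$. Likewise they run along the last side
below $d-c_0\lambda$. After trimming the mirrors, the system is therefore
sequential for large $\lambda$.

Finally, a symplectic embedding of a neighborhood of a compact convex subset of
$\R^{2n}$ agrees near this set with a compactly supported Hamiltonian
diffeomorphism (extension after restriction, see \cite{MS}). Apply this to $A$
and to $A'\Phi$. Then $A'\Phi A^{-1}$ has such an extension near $A(K)$, and
Lemma \ref{words} approximates it by maps $\Psi$.
\end{proof}

\begin{corollary}\label{inmeasure}
Let $U\subset\R^n$ be a closed cube and $\Phi$ a measure preserving automorphism
of $U\times B$. There are sequential systems on $U\times\{|\xi|\le1-1/k\}$ whose
ray tracing maps converge to $\Phi$ in measure as $k\to\infty$.
\end{corollary}
\begin{proof}
By Theorem \ref{smooth} it suffices to approximate $\Phi$ by Hamiltonian
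diffeomorphisms supported in the interior of $U\times B$. We recall the argument,
which goes back to \cite{Ka}. The map $\Phi$ is a limit of permutations of the
cubes of fine grids. These are products of transpositions of cubes with a common
face, and it is enough to exchange such cubes as sets, up to a small measure.

Their union is the product of a rectangle in a plane $(x_i,\xi_i)$ and a cube
$C$. Identify the open rectangle with a disc by an area preserving map that takes
its halves to half-discs. Take the Hamiltonian of the half-turn, cut it off near
the boundary circle, and multiply it by a cutoff function equal to $1$ on most
of $C$. Its time-one map does what is required.
\end{proof}

The mirrors of Theorem \ref{smooth} cannot be replaced by closed convex mirrors
of bounded size. For a convex body $C$, the reflection in $\partial C$ acts on an
oriented line at the point where the line leaves $C$. Glutsyuk asked \cite{OP}
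whether every Hamiltonian map of the set of lines meeting the interior of $C$ is
a limit of compositions of reflections in hypersurfaces close to $\partial C$.

\begin{proposition}
Let $r,\e>0$. There is a Hamiltonian diffeomorphism $\Phi$ of the space of
oriented lines, supported in the lines that meet $\{|y|<\e\}$, with the following
property. On the lines through the origin, $\Phi$ is not a uniform limit of
compositions of reflections in closed convex hypersurfaces of positive
curvature contained in $\{|y|\le r\}$.
\end{proposition}
\begin{proof}
We apply the Lax-Oleinik construction to the generating function of \cite{BM}.
Write a line as $(u,p)$, with direction $u$ and foot point $p\perp u$. Let
$h_1,\dots,h_N$ be the support functions of the mirrors, and put
\[
f(u_N)=\max_{u_0,\dots,u_{N-1}\in S^n}\ \sum_{j=1}^Nh_j(u_{j-1}-u_j).
\]
At a maximum $u_{j-1}\ne u_j$. Otherwise move $u_{j-1}$ by $\pm t$ along a great
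circle. The mean of the two values of the $j$-th term grows by at least
$ct-O(t^2)$, with $c>0$. By convexity the mean for the preceding term drops by at
most $O(t^2)$. This contradicts maximality.

Let $y_j=\nabla h_j(u_{j-1}-u_j)$. This is the point of the $j$-th mirror at
which the direction $u_{j-1}$ is reflected into $u_j$. Stationarity gives
$y_1\parallel u_0$ and $y_{j+1}-y_j\parallel u_j$. So the composition takes a
line through the origin to the line $(u_N,p)$ through $y_N$. Moreover,
\[
f(u)\ge f(u_N)-\langle y_N,u-u_N\rangle\quad\text{for all }u\in S^n.
\]
Hence $f$ is Lipschitz, $f''\ge-r$ along great circles, and $\nabla f(u_N)=-p$
wherever $f$ is differentiable.

Choose a smooth $g$ on $S^n$ with $|\nabla g|<\e/2$ and with $g''<-r$ somewhere.
Cutting off the Hamiltonian $g(u)$, we obtain $\Phi$ with
$\Phi(u,0)=(u,-\nabla g(u))$. If $\Phi$ were a limit of compositions, the
corresponding gradients $\nabla f$ would converge to $\nabla g$ in $L^\infty$.
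This would give $g''\ge-r$.
\end{proof}

\section{Weak solutions of Problem \ref{pmain}}\label{weak}

For a rectifiable curve $\gamma$ define the measure $m_\gamma$ on
$\R^{n+1}\times S^n$ by
\[
\int f\,dm_\gamma=\int[f(\gamma,\dot\gamma)+f(\gamma,-\dot\gamma)]\,dt.
\]
If $\gamma$ has end ports $s,s'$, put
$\pi_\gamma=\delta_{(s,s')}+\delta_{(s',s)}$. For a finite measure $Q$ on curves
let $m_Q=\int m_\gamma\,dQ$ and $\pi_Q=\int\pi_\gamma\,dQ$. Thus every curve is
used in both directions.

A \emph{chord} of an open set is a component of its intersection with a line.
Suppose that the curves are made of chords of a given open set. The \emph{load}
of $Q$ is the $Q$-integral of the counting measure on their unoriented chords.
Since $d\Lambda=d\mu\,dt$,
\begin{equation}\label{load}
m_Q\le\Lambda\quad\text{if and only if the load is at most }\mu.
\end{equation}

\begin{definition}
Let $W$ be a closed set. Consider finite polygonal lines that begin and end on
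$\partial D$, whose other vertices lie in $W\cap D$, and whose sides are chords
of $D\setminus W$. A \emph{$W$-flow} is a finite measure $Q$ on such lines with
$m_Q\le\Lambda$. It is a \emph{weak solution} with plan $\pi_Q$ if $W$ is a
finite union of horizontal hyperplanes, each meeting $\partial D$ in a set of
zero area.
\end{definition}

No reflection law is imposed at the vertices. Chords that end tangentially, or
on a set of zero area, form a null set and will be ignored.

We first treat flows that bounce off a \emph{wall}, by which we mean a finite
union $W\subset D$ of closed solid boxes with edges parallel to the axes. A ray
arriving at $y\in\partial W$ is recorded by $(y,\xi)$, where $\xi\in B$ is the
tangential part of its direction. A departing ray is recorded by its reversal.
The following lemma is a form of Plakhov's theorem on rough surfaces \cite{Pl}.

\begin{lemma}\label{coat}
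Let $W$ be a wall and $\phi_y$, $y\in\partial W$, a measurable family of measure
preserving automorphisms of $B$. There are reflector systems in the interior of
$W$ whose maps from arriving to departing rays converge in measure to
\[
(y,\xi)\mapsto\bigl(y,\phi_y^{-1}(-\phi_y(\xi))\bigr).
\]
\end{lemma}
\begin{proof}
The automorphisms of $B$ form a separable topological group under convergence in
measure. By Lusin's theorem we may assume that $\phi_y$ is constant on each of
finitely many disjoint flat cubes covering most of $\partial W$. Let $\phi$ be
one of its values.

Apply Corollary \ref{inmeasure} to $\id\times\phi$, and close the system by a
large flat mirror on $z=d$. Put $\kappa(x,\xi)=(x,-\xi)$. If $\kappa P(s)=P(s')$,
then the ray $s$ returns from the flat mirror along the trajectory of $s'$.
By Remark \ref{measure}, the map $P^{-1}\kappa P$ is as close as we like, in
measure, to the required map on $U\times B$.

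Fix such a system. Let $Z$ be the union of its mirrors and of the trajectories
of the compact set of rays on which it is sequential. Then $Z$ is compact, lies
in a box $U'\times[0,d]$, and meets $z=0$ exactly in the aperture $U$. We place
disjoint small similar copies of $Z$ in $W$, so that each meets $\partial W$
exactly in its aperture.

Suppose that finitely many copies have been placed. In the uncovered part of the
interior of the flat cube choose a compact set with half of its area. This set
has positive distance from all earlier copies. Cover it by a fine grid of copies
of $U'$, and put a copy of $Z$ behind each. We may take $U'$ so large that these
are disjoint. The new apertures cover at least the fraction $|U|/(2|U'|)$ of the
uncovered area. After finitely many steps the apertures cover as much as we
like. Since the copies are disjoint, they do not disturb each other's rays.
\end{proof}

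\begin{lemma}\label{route}
If $W$ is a wall and $Q$ is a $W$-flow, then $\pi_Q$ is realizable.
\end{lemma}
\begin{proof}
Discarding a small mass, we may assume that the number of sides is bounded. Cut
$\Sigma$ into finitely many small cells. The \emph{type} of a line consists of
its number of sides and the cells of its first and last ports. Let
$\theta_{ij}\mu$ be the distribution of the oriented $j$-th side of the lines of
type $i$. If $c^*$ is the reversal of the chord $c$, then (\ref{load}) gives
\[
\sum_{i,j}\bigl(\theta_{ij}(c)+\theta_{ij}(c^*)\bigr)\le1.
\]
We claim that there are sets $E_{ij}\subset\{\theta_{ij}>0\}$ such that
\begin{enumerate}
\item[(a)] the sets $E_{ij}$ and their reversals are pairwise disjoint;
\item[(b)] the measures $\mu|_{E_{ij}}$ and $\theta_{ij}\mu$ have the same
distribution of initial points and the same distribution of end points.
\end{enumerate}

This is an extreme point argument, as in \cite{GKRS}. Orient all chords in a
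measurable way. The functions $\theta_{ij}(c)$, $\theta_{ij}(c^*)$ and the
remainder form a finite partition of unity $(\theta_\alpha)$. Consider all
measurable partitions of unity $(\theta'_\alpha)$ such that $\theta'_\alpha=0$
where $\theta_\alpha=0$, and $\theta'_\alpha\mu$ has the same two distributions
of endpoints as $\theta_\alpha\mu$. They form a weak-$*$ compact convex set. Take
an extreme point.

Suppose that two of its functions exceed some $\eta>0$ on a set $F$ of positive
measure. In local coordinates $(q,q')\in\R^n\times\R^n$ for the two endpoints we
have $d\mu=w\,dq\,dq'$, and we may assume that $w$ is bounded below by a positive
constant on $F$. For small $h\ne0$ there is a set $F_0$ of positive measure whose
four translates $F_{kl}=F_0+(kh,lh)$, $k,l\in\{0,1\}$, are disjoint and lie in
$F$. The function $w^{-1}\sum(-1)^{k+l}1_{F_{kl}}$ contributes nothing to either
distribution of endpoints. A small multiple of it, of either sign, can be added
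to one of the two functions and subtracted from the other. This contradicts
extremality. So the extreme point consists of indicator functions, and the claim
follows.

The $j$-th side ends where the next one begins. By (b), at almost every
$y\in\partial W$ the rays arriving along $E_{ij}$ and those departing along
$E_{i,j+1}$ are recorded by two subsets of $B$ of equal measure. By (a), all
these subsets are disjoint. Choose $\phi_y$ so that it takes each such pair to a
pair of opposite sets. This can be done measurably in $y$: identify $B$ with a
symmetric interval by an odd measure preserving map, and use monotone
rearrangements.

The map of Lemma \ref{coat} now sends the chords of $E_{ij}$ onto those of
$E_{i,j+1}$. Following the chords, we obtain a measure preserving injection $P$
on the set $G$ of entry ports of $\bigcup_iE_{i1}$. By Lemma \ref{coat} and
Remark \ref{measure}, there are systems with $P_{R_k}\to P$ in measure on $G$.
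Since $P_{R_k}$ is an involution, $P_{R_k}\to P^{-1}$ on $P(G)$, and this set is
disjoint from $G$ by (a). Hence $\pi'+\pi'^*$ is realizable, where
$\pi'=(\id,P)_\#(\mu|_G)$. This plan and $\pi_Q$ give the same mass to every
product of two cells. Refining the cells finishes the proof.
\end{proof}

A wall only sends light back. The next lemma shows that a long tube can pass all
the light that enters it and rearrange it at will. Let $U=[0,1]^n$, and let
$\Sigma_0$ be the set of inward ports at the two ends of the tube
$U\times[-H,H]$.

\begin{lemma}\label{tube}
For every $\e>0$ there are $H$ and a measurable family of measures $Q_{s,s'}$,
$s,s'\in\Sigma_0$, of mass at most $1$, with the following properties. The
measure $Q_{s,s'}$ is carried by polygonal lines in the tube, with end ports
$s,s'$ and with the other vertices on the lateral surface. If $\omega$ is a
measure on $\Sigma_0\times\Sigma_0$ and the sum of its two marginals is at most
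$\mu$, then $Q=\int Q_{s,s'}\,d\omega$ satisfies $m_Q\le\Lambda$, and the mass
of $Q$ is at least that of $\omega$ minus $\e$.
\end{lemma}
\begin{proof}
Consider a random walk in $U\times[0,\infty)$. A ray moves upwards along a
straight line. When it meets the lateral surface, at a point with inner normal
$\nu$, it is given a new direction with probability density
$2\langle v,\nu\rangle/b_n$ on $\{\langle v,\nu\rangle>0,\ v_z>0\}$. After each
collision the probability of gaining height at least $1$ before the next one is
bounded below. So almost surely the walk reaches every height after finitely
many collisions.

Start the walks at $z=0$ with distribution $\mu$. Their load is at most $\mu$, by
induction on the number of sides counted. Indeed, if upward chords have load at
most $\mu$, the rays arrive on the lateral surface with density at most $b_n/2$
per unit area. They then depart with distribution at most $\mu$.

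The states $(x,\xi)$ at integer heights form a Markov chain with a kernel
$\mathsf P$. The distribution at height $1$ is at most $\mu$ and has the same
mass, so $\mu/b_n$ is an invariant probability measure. We remove the null set of
states that are vertical or aimed at an edge; from the other states the chain
almost surely avoids it. Let $y_1$ be the first collision point of a state $s$.
The densities of the second and third collision points have a positive sum on
the whole lateral surface above $y_1$. If $\mu(A)>0$ and $m$ is large, a part of
$A$ of positive measure, placed at height $m$, consists of rays that start on
this surface. Hence $\mathsf P^m(s,A)>0$ for all large $m$.

The chain is thus irreducible and aperiodic, with an invariant probability
measure. For such chains $\mathsf P^m(s,\cdot)$ converges to that measure in
total variation for almost every $s$ \cite[Theorem 1]{Ti}.

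Now let $H$ be a large integer. From $s\in\Sigma_0$ run this walk, or its mirror
image, until it crosses the middle section $z=0$. Retain only the walks that
have had a collision by then. Let $\tau_s$ be the distribution of the unoriented
line along which they cross. Then $\tau_s$ is within $\delta(s)$ of the
normalized \'etendue in total variation norm, where $\int\delta\,d\mu\le\e$ for
large $H$. So $\min(\tau_s,\tau_{s'})$ has mass at least
$1-\delta(s)-\delta(s')$.

Choose a line with distribution $\min(\tau_s,\tau_{s'})$, and take walks from $s$
and from $s'$ conditioned to cross along it. If they start at opposite ends,
their last sides coincide, and we join them along this side. If they start at the
same end, their last sides coincide too; we erase this side and join them at its
initial point. This defines $Q_{s,s'}$.

The estimate of the mass follows from the hypothesis on the marginals of
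$\omega$. By the same hypothesis, the walks used from the bottom have a total
distribution dominated by that of the walks started from $\mu$. Every side with a
point below $z=0$ belongs to one of these walks. The other sides belong to walks
from the top. Hence the load is at most $\mu$.
\end{proof}

\begin{theorem}\label{plates}
The plan of a weak solution is realizable.
\end{theorem}
\begin{proof}
Let $Q$ be a weak solution. Fix $\e>0$, take $H$ from Lemma \ref{tube}, and let
$t>0$ be small. In each of the hyperplanes choose finitely many disjoint closed
cubes of side $t$ that cover its intersection with $D$ up to area $\e$. They can
be kept in a compact subset of $D$ independent of $t$. By (\ref{load}), the
lines with an intermediate vertex outside the open cubes have mass $O(\e)$. We
discard them.

Cut the space along the hyperplanes, and move the pieces apart vertically to
open gaps of height $2Ht$. The sides of the lines move with the pieces, by
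$O(t)$, while $D$ stays fixed. The two copies of each cube are the ends of a tube
across a gap. Surround the lateral surface of each tube by a thin wall inside the
gap. For small $t$ the union $W$ of these walls lies in $D$.

The two sides at a former vertex determine two ports $s,s'$ of one tube. We join
them according to the scaled measure $Q_{s,s'}$, independently at different
vertices. Let $\omega$ be the distribution of the pairs $(s,s')$ for one tube,
summed over all vertices. The sum of its marginals is at most $\mu$ by
(\ref{load}). So the new measure on lines satisfies $m_Q\le\Lambda$ inside the
tubes. The mass lost is at most $\e t^n$ per tube, and $O(\e)$ in all.

Almost every original line has its ends at smooth points of $\partial D$ off the
hyperplanes, and is transversal to $\partial D$ there. For such a line and all
small $t$, the translated inner sides remain in $D$. The end sides can be
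prolonged or shortened to $\partial D$ within their own pieces, each end moving
by less than a third of the length. The new end ports tend to the old ones as
$t\to0$. We discard the lines for which $t$ is not small enough; their mass tends
to zero. Distinct retained sides give distinct chords, so the load in each piece
is still at most $\mu$.

We have obtained $W$-flows whose plans tend to $\pi_Q$ when first $t\to0$ and
then $\e\to0$. These plans are realizable by Lemma \ref{route}.
\end{proof}

\section{Fermat's principle and weak solutions}\label{var}

\begin{theorem}\label{flows}
Every symmetric admissible plan $\pi$ is a weak limit of plans of weak solutions.
\end{theorem}
\begin{proof}
\emph{Step 1: curves.} Consider rectifiable curves $\gamma$ in $\Db$ with ends on
$\partial D$, each marked with two arbitrary ports based at its ends. Form the
convex cone of pairs $(\pi_Q,m_Q+m')$, where $Q$ is a finitely supported measure
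on marked curves and $m'\ge0$ is a measure on $\Db\times S^n$, even in $v$. We
claim that $(\pi,\Lambda|_{D\times S^n})$ is in its weak closure.

Otherwise the Hahn-Banach theorem gives a continuous symmetric function $c$ and a
continuous even function $a$ with
\[
a\ge0,\qquad c(s,s')\le\int a(\gamma,\dot\gamma)\,dt,\qquad
\int c\,d\pi>\int_{D\times S^n}a\,d\Lambda.
\]
The middle inequality holds for every curve $\gamma$ marked with $s,s'$. Then
$c\le l_{a+\eta}$ for every $\eta>0$, which contradicts (\ref{F}) for small
$\eta$.

Weak convergence of nonnegative measures on a compact metric space is metrizable.
So there are finitely supported $Q_k$ with $\pi_{Q_k}\to\pi$ and
$m_{Q_k}\to m\le\Lambda|_{D\times S^n}$.

\emph{Step 2: tails.} Fix $\e>0$. Choose a continuous function
$0\le\zeta\le1$ on $\Sigma$ with $\int(1-\zeta)\,d\mu<\e$, supported in the ports
that point strictly inwards at smooth boundary points. Multiply $Q_k$ by
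$\zeta(s)\zeta(s')$. By (\ref{E}) the limit plan loses mass at most $2\e$.

There is $t_0>0$ such that $y-tv\notin\Db$ for $(y,v)\in\supp\zeta$ and
$0<t\le2t_0$. At each marked port $(y,v)$ attach to the curve the tail
$\{y-tv:0\le t\le t_0\}$. The maps $(y,v,t)\mapsto(y-tv,\pm v)$,
$0<t\le t_0$, are injective, and their images are disjoint and lie over the
complement of $\Db$. By (\ref{E}), the limit contribution of the tails is at most
$\Lambda$ there. Passing to a subsequence, we again have
$m_{Q_k}\to m\le\Lambda$.

Since $D$ is Lipschitz, there are diffeomorphisms of $\R^{n+1}$ arbitrarily
$C^1$-close to the identity that take $\Db$ into $D$. Apply one to all curves,
so close to the identity that the new limit satisfies $m\le(1+\e)\Lambda$.

We take this change and all later ones so small that two properties hold. The
part of each curve between its tails stays in $D$. Each tail stays so close to
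the original one, in position and direction, that when followed outwards it first
meets $\partial D$ at a port within $\e$ of the marked port. The smallness
required does not depend on $k$, since $\supp\zeta$ is compact.

\emph{Step 3: averaging.} Apply to the curves a random rigid motion
$y\mapsto Oy+b$, with a continuous probability density $\rho(O)\chi(b)$ supported
near the identity. This averaging preserves $\Lambda$. Rigid motions act
transitively on $\R^{n+1}\times S^n$, so it is an integral operator with a
continuous kernel. It therefore turns weak convergence of measures supported in a
fixed compact set into uniform convergence of densities.

Fix a large $k$. Replace the finitely many curves by fine inscribed polygons,
which changes $m_{Q_k}$ arbitrarily little in the weak topology. The averaged
measure $Q$ then satisfies $m_Q\le(1+2\e)\Lambda$.

\emph{Step 4: hyperplanes.} Discard a set of rotations $O$ of probability less
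than $\e$, so that all sides satisfy $|v_z|\ge\eta$ for some $\eta>0$. Take
horizontal hyperplanes at spacing $\delta$, covering the range of heights of the
curves and meeting $\partial D$ in sets of zero area. Retrace each polygon from
its initial point, keeping the directions of its sides. On each side travel the
original length and then continue to the next hyperplane.

Every side is translated and lengthened by $O(\delta)$. For a given polygon these
changes depend on $O$ and on the vertical part $b_z$ of $b$, but not on its
horizontal part. Fix $O$ and a side, with direction $v$. For $b=(0,b_z)$, let
$J_\delta(b_z)$ be the range of heights of the new side, and let
$X_\delta(z,b_z)$ be the horizontal position of its line at height $z$. After
averaging over $b$, the length on this side has density
\[
\frac1{|v_z|}\int\chi\bigl(x-X_\delta(z,b_z),b_z\bigr)\,
1_{J_\delta(b_z)}(z)\,db_z
\]
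at the point $(x,z)$. The value $\delta=0$ corresponds to the old side. We have
$X_\delta=X_0+O(\delta)$, and the ends of $J_\delta(b_z)$ are within $O(\delta)$
of those of $J_0(0)+b_z$. So this density converges as $\delta\to0$, uniformly in
$(x,z)$ and in $O$. The distribution of $v$ has a bounded density, and there are
finitely many sides. Hence $m_Q\le(1+3\e)\Lambda$ for small $\delta$.

Cut each tail where it first meets $\partial D$, declare every crossing of a
hyperplane a vertex, and divide $Q$ by $1+3\e$. The result is a weak solution.
Its plan is obtained from a plan close to $\pi$ by removing mass $O(\e)$ and
moving ports by at most $\e$.
\end{proof}

\section{Connection with the Monge-Kantorovich problem}\label{MK}

Condition (\ref{E}) is the constraint of a mass transfer problem between rays,
and (\ref{F}) limits the capacity of the domain through which the mass moves. In
the dual problem the index is the multiplier of the capacity constraint. We use
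Sion's minimax theorem \cite{Si} and the Kantorovich and Kantorovich-Rubinstein
duality theorems \cite[Chapter 1]{Vi}. Note that $l_a$ is concave and positively
homogeneous in $a$.

\begin{proposition}\label{dual}
Let $c\ge0$ be continuous and symmetric on $\Sigma\times\Sigma$. The maximum of
$\int c\,d\pi$ over admissible plans equals
\begin{equation}\label{dualvalue}
\inf\Bigl\{2\int\zeta\,d\mu+\int_{D\times S^n}a\,d\Lambda\ :\
\zeta(s)+\zeta(s')+l_a(s,s')\ge c(s,s')\Bigr\},
\end{equation}
where $\zeta\ge0$ is continuous on $\Sigma$ and $a$ is an index.
\end{proposition}
\begin{proof}
Let $\mathcal P$ be the compact convex set of symmetric plans satisfying
(\ref{E}). By homogeneity the maximum equals
\[
\max_{\pi\in\mathcal P}\ \inf_a\Bigl[\int(c-l_a)\,d\pi
+\int_{D\times S^n}a\,d\Lambda\Bigr].
\]
The expression is affine in $\pi$ and convex in $a$, so the two operations can be
exchanged. For fixed $a$, maximizing $\int(c-l_a)\,d\pi$ over $\mathcal P$ is the
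Kantorovich problem for $(c-l_a)_+$ with both marginals $\mu$. Take its dual and
replace the two potentials by their mean. This gives (\ref{dualvalue}).
\end{proof}

We next consider the analogue, for an extended source, of the problem in
\cite{GO}. Let $\Omega,T\subset\partial D$ be disjoint Borel sets. Let $G,G'$ be
sets of ports based in $\Omega$ and $T$, with $\mu(G)=\mu(G')$. Denote by $I$ and
$L$ the densities of the projections of $\mu|_G$ and $\mu|_{G'}$ to
$\partial D$. These are the input and output intensities of light of unit
radiance.

\begin{proposition}\label{cut}
There is an admissible plan with marginals $\mu|_G$ and $\mu|_{G'}$ if and only if
\begin{equation}\label{cutineq}
\int_\Omega\zeta I\,d\sigma-\int_T\zeta L\,d\sigma\le b_n\int_D|\nabla\zeta|\,dy
\end{equation}
for every Lipschitz function $\zeta$ on $\Db$.
\end{proposition}
\begin{proof}
For a plan with these marginals $\hat\pi=\pi+\pi^*$, and (\ref{E}) holds. Recall
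that $\int_{S^n}|\langle w,v\rangle|\,dv=2b_n|w|$. If $\pi$ is admissible and
$\zeta$ is smooth, take $a=|\langle\nabla\zeta,v\rangle|+\eta$ in (\ref{F}) and
let $\eta\to0$. This gives (\ref{cutineq}). Lipschitz functions are treated by
extension and mollification.

Conversely, fix $a$. The minimum of $\int l_a\,d\pi$ over plans with the given
marginals equals the left side of (\ref{cutineq}) for some $\zeta$ that is
$1$-Lipschitz for $l_a$. Then $|\langle\nabla\zeta,v\rangle|\le a$ almost
everywhere, so this minimum is at most $\frac12\int_{D\times S^n}a\,d\Lambda$. By
the minimax theorem, a single plan satisfies the bound for all $a$.
\end{proof}

Condition (\ref{cutineq}) is the cut condition for a continuous flow of capacity
$b_n$ \cite{St}. A bound of this kind on the thickness of a device was found in
wave optics by Miller \cite{Mi}. Taking $|\nabla\zeta|\le1$, we see that
$b_n|D|$ must be at least the cost of transferring $I$ to $L$ for Monge's
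original cost $|y-y'|$.

\section{Existence of reflector systems in a given housing}\label{main}

\begin{theorem}\label{mainthm}
A plan is realizable in $D$ if and only if it is admissible.
\end{theorem}
\begin{proof}
Necessity is Lemma \ref{nec}. If $\pi$ is admissible, so is the symmetric plan
$\hat\pi$. By Theorem \ref{flows}, $\hat\pi$ is a limit of plans of weak
solutions, and these are realizable by Theorem \ref{plates}. Hence $\hat\pi$ is
realizable, and so is $\pi\le\hat\pi$.
\end{proof}

\begin{corollary}
For $c$ as in Proposition \ref{dual}, the supremum of
$\int c(s,P_R(s))\,d\mu(s)$ over all reflector systems in $D$ equals
(\ref{dualvalue}). For $G,G'$ as in Proposition \ref{cut}, there are systems in
$D$ sending all but an arbitrarily small part of $G$ into $G'$ if and only if
(\ref{cutineq}) holds.
\end{corollary}
\begin{proof}
The first statement follows from the theorem and Proposition \ref{dual}. For the
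second, let $\pi_k\le\pi_{R_k}$ converge to a plan with marginals $\mu|_G$ and
$\mu|_{G'}$. As in Remark \ref{measure}, the marginals converge in $L^1$, so
$\pi_{R_k}(G\times G')\to\mu(G)$. Conversely, if this limit holds, every limit
point of $\pi_{R_k}|_{G\times G'}$ is a realizable plan with these marginals.
\end{proof}

Plakhov and Roshchina \cite{PR} showed that no mirror body is invisible in all
directions. For approximate invisibility, theirs is the only obstruction.

\begin{corollary}
Let $V=-V\subset S^n$ be measurable and $D_r=\{1<|y|<r\}$. Let $\pi$ be the plan
in which every ray that enters the outer sphere with direction in $V$ leaves it
along the same oriented line. If $S^n\setminus V$ has positive measure, then
$\pi$ is realizable in $D_r$ for all large $r$. Otherwise it is realizable for
no $r$.
\end{corollary}
\begin{proof}
The plan is symmetric and satisfies (\ref{E}). If $V$ has full measure, take
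$a=1$. The left side of (\ref{F}) is then at least $|S^n|$ times the volume of
the whole ball of radius $r$, so (\ref{F}) fails.

Suppose that $S^n\setminus V$ has positive measure. By Remark \ref{norms} we may
assume that $a(y,\cdot)$ is a norm. A nonzero seminorm vanishes only on a null
subset of $S^n$, so by compactness
\[
\max_va(y,v)\le C_V\int_{S^n\setminus V}a(y,v)\,dv.
\]
The lines that miss the unit ball contribute at most
$\int_{D_r\times V}a\,d\Lambda$ to $\int l_a\,d\pi$.

The set of all lines that meet the unit ball has \'etendue independent of $r$.
Let $r>2$, and choose $t$ uniformly in $(r/2,r)$. Join the entry and exit points
of such a line by two radial segments and a shortest arc on the sphere of radius
$t$. The total length measure of these curves is rotation invariant, and its mass
per unit of radius is bounded independently of $r$. So its density is at most
$Cr^{-n}$. These lines therefore contribute at most
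\[
CC_Vr^{-n}\int_{D_r\times(S^n\setminus V)}a\,d\Lambda,
\]
and (\ref{F}) holds as soon as $r^n\ge CC_V$.
\end{proof}

\end{document}
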